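\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\inv}{inv}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\X}{\mathcal{X}}

\title{Prime twists of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $A$ be any abelian variety of dimension $g$ over any number field. We prove that the quadratic twists of $A$ by primes have average rank at most $28g^3$. The proof varies the Cassels--Tate pairing on an extremal member of the isogeny class of $A$. When the Galois action on $A[2]$ is large we obtain more: a bound independent of $g$, a positive density of prime twists of rank at most one, and, for elliptic curves over $\Q$, rank at most one for more than $62\%$ of prime twists.
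\end{abstract}

\maketitle

\section{Introduction}

\subsection{Silverman's conjecture}

Let $A$ be an abelian variety over a number field $K$. We write $A^\chi$ for its twist by a quadratic character $\chi$, and $A^{(d)}$ when $\chi$ corresponds to $K(\sqrt d)$. Let $r_2(A)$ be the corank of the $2^\infty$-Selmer group of $A$. It is an isogeny invariant, and it bounds the rank of $A(K)$ from above. The study of twists by primes has been guided by the following conjecture (see \cite{Ono,OS,KL}).

\begin{conjecture}[Silverman]\label{conj}
For every elliptic curve $E/\Q$, the primes $p$ such that one of $E^{(\pm p)}$ has rank zero form a set of positive lower density. The same holds with positive rank in place of rank zero.
\end{conjecture}

Behind this conjecture is the expectation that one ramified prime is enough to make the rank small, however large the rank or the Selmer groups of the original variety may be. The purpose of this note is to prove this, up to an error depending only on the dimension, for all abelian varieties over all number fields.

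\begin{remark}
Cases of Conjecture \ref{conj} were obtained by Ono \cite{Ono}, Ono--Skinner \cite{OS}, Coates--Li--Tian--Zhai \cite{CLTZ} and Kriz--Li \cite{KL2,KL}. These works treat elliptic curves over $\Q$ under $2$-adic hypotheses on an $L$-value, a Fourier coefficient or a Heegner point.
\end{remark}

\begin{remark}
For the family of all quadratic twists of $E/\Q$, Smith \cite{SmI,SmII,Sm25} proved that $r_2\le1$ with density one. His method also applies to many abelian varieties. It works with twists that have many prime factors, so it gives no information on primes.
\end{remark}

\subsection{Main results}

Fix a finite set $S$ of places of $K$ containing the archimedean places, the places above $2$ and the places of bad reduction of $A$. Let $\xi=(\xi_v)_{v\in S}$ be a collection of local quadratic characters, possibly trivial. Let $\X_\xi$ be the set of quadratic characters $\chi$ of $G_K$ such that
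\begin{center}
$\chi_v=\xi_v$ for all $v\in S$, and $\chi$ is ramified at exactly one prime $\p=\p(\chi)$ outside $S$.
\end{center}
If $\X_\xi$ is nonempty we call it a \emph{prime family}. It is then infinite (Lemma \ref{lem:cft}), and we order it by the norm of $\p(\chi)$. For $K=\Q$, the signed primes $d=\pm p$ with $p\notin S$ make up finitely many prime families.

\begin{theorem}\label{thm:main}
Let $A$ be an abelian variety of dimension $g$ over a number field $K$. For every prime family $\X_\xi$ we have
$$\limsup_{x\to\infty}\ \frac{1}{\#\{\chi\in\X_\xi:\mathrm N\p(\chi)\le x\}}\sum_{\substack{\chi\in\X_\xi\\ \mathrm N\p(\chi)\le x}}2^{r_2(A^\chi)}\le 2^{28g^3}.$$
In particular, the upper limit of the average rank of $A^\chi(K)$ is at most $28g^3$, and the twists of rank at least $28g^3+R$ have upper density at most $2^{-R}$.
\end{theorem}

\begin{remark}
Nothing is assumed about the torsion, endomorphisms, polarizations or modularity of $A$, and the bound does not involve $K$ or $S$. A $2$-descent cannot give such a bound. Indeed, the $2$-Selmer ranks in a prime family all lie within $2g$ of one number (see \eqref{eq:codim}), and this number is unbounded as $A$ varies. The powers $E^g$ of an elliptic curve show that a bound for the average of $r_2$ must grow at least linearly in $g$.
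\end{remark}

For a generic abelian variety the dependence on $g$ disappears.

\begin{theorem}\label{thm:sp}
Assume that $A$ is principally polarized and that $\Gal(K(A[2])/K)=\mathrm{Sp}_{2g}(\F_2)$. Then the bound $2^{28g^3}$ in Theorem \ref{thm:main} can be replaced by $12$.
\end{theorem}

Under hypotheses of the same kind we reach rank at most one, for several varieties at once.

\begin{theorem}\label{thm:sim}
Let $A_1,\dots,A_k$ be principally polarized abelian varieties over $K$. Put $A=\prod A_i$ and $G=\Gal(K(A[2])/K)$. Assume that
\begin{enumerate}
\item the $G$-modules $A_i[2]$ are absolutely irreducible and pairwise non-isomorphic,
\item $H^1(G,A[2])=0$,
\item some element of $G$ fixes no nonzero point of $A[2]$.
\end{enumerate}
Let every $\xi_v$ be trivial. Then $\X_\xi$ is a prime family, and it has a subset of positive density on which, for all $i$,
$$r_2(A_i^\chi)\le\begin{cases}0,&\text{if }\dim\Sel_2(A_i)\text{ is even},\\ 1,&\text{if }\dim\Sel_2(A_i)\text{ is odd}.\end{cases}$$
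\end{theorem}

For one elliptic curve the proportions can be made large. Put
$$\delta=\prod_{j\ge1\text{ odd}}(1-2^{-j})=0.4194\ldots.$$

\begin{theorem}\label{thm:ell}
Let $E/\Q$ be an elliptic curve with $\Gal(\Q(E[2])/\Q)\cong S_3$. Among the signed primes $d$ for which $E^{(d)}$ has root number $+1$ (resp.\ $-1$), those with $r_2(E^{(d)})=0$ (resp.\ $1$) have lower density at least $\delta$ (resp.\ $2\delta$). Hence $r_2(E^{(d)})\le1$ for at least $62.9\%$ of all signed primes.
\end{theorem}

\begin{remark}\label{rem:converse}
The $2$-converse theorem in the preprint \cite{OAI} states that if $E/\Q$ has $r_2(E)\le1$, then its analytic and algebraic ranks both equal $r_2(E)$ and $\Sha(E)$ is finite. For corank zero see also \cite{BT}. Combined with it, Theorem \ref{thm:ell} shows that a majority of the prime twists of $E$ satisfy the rank part of the Birch and Swinnerton-Dyer conjecture. None of our four theorems depends on these preprints.
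\end{remark}

\begin{remark}
One expects $r_2(E^{(d)})\le1$ for a set of signed primes of density one. We do not prove this, and we do not expect $28g^3$ to be the true order of magnitude in Theorem \ref{thm:main}.
\end{remark}

\subsection{Novelty of the proof}

A prime twist changes the $2$-Selmer group very little, but it can change the Cassels--Tate pairing on that group completely. The change is governed by a Frobenius element. This was found by Smith \cite{Sm16} and developed by Harpaz \cite{Har}, Morgan \cite{Mor} and Morgan--Skorobogatov \cite{MS}. In particular, for suitable $A$ with $A[2]$ absolutely irreducible, Morgan shows that every admissible pairing occurs for some quadratic twist. Lemma \ref{lem:var} is a form of his formula, and Theorem \ref{thm:sim} is a version of his result for one prime and several varieties.

For a general $A$ there is an obstruction. Let $U\subseteq A[2]$ be a Galois submodule. The pairing between classes coming from $U$ and classes coming from $U^\perp$ does not vary in this way. If there are too many such classes, the pairing can have a huge kernel for every twist in the family.

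We remove the obstruction by moving in the isogeny class. We choose the variety that maximizes the product of the order of a $2$-Selmer group and a local volume. The obstruction attached to $U$ is, up to $O(g)$, the increase in the logarithm of this product from $A$ to $A/U$. At the maximum it is therefore $O(g)$ for all $U$ at once (Proposition \ref{prop:iso}). A first moment computation, organized by the submodules $U$, then bounds the kernel. Smith also passes to isogenous curves and compares Tamagawa ratios in \cite{SmII,Sm25}, for the family of all twists. The new point here is an extremal choice that works for every abelian variety and needs only one ramified prime.

\section{Examples}

\begin{example}
Let $E/\Q$ be an elliptic curve and let $F$ be a number field of degree $m$. Apply Theorem \ref{thm:main} to the Weil restriction of $E_F$ to $\Q$. We find that the average rank of $E^{(\pm p)}(F)$ over the rational primes $p$ is at most $28m^3$, whatever $E$ and $F$ are. If $E$ has full rational $2$-torsion and $F$ is multiquadratic, all composition factors of the $2$-torsion of this Weil restriction are trivial. So this case is very far from the hypotheses of Theorems \ref{thm:sp} and \ref{thm:sim}.
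\end{example}

\begin{example}
Let $J/\Q$ be the Jacobian of $y^2=x^m-x-1$, with $m\ge3$ odd. The polynomial has Galois group $S_m$ by \cite{Osa}. The module $J[2]$ is the absolutely irreducible complement of the constants in $\F_2^m$. Shapiro's lemma gives $H^1(S_m,J[2])=0$, and an $m$-cycle fixes no nonzero point. By Theorem \ref{thm:sim}, $J^{(p)}$ has rank at most one for a positive proportion of primes $p$.
\end{example}

\begin{example}
Let $E_1,\dots,E_k$ be elliptic curves over $\Q$ with mod $2$ image $S_3$, whose discriminants are pairwise distinct modulo squares. The group $G\subseteq S_3^k$ acts on the $k$ factors of $(\mathbb Z/3)^k$ through distinct characters. Its intersection with $(\mathbb Z/3)^k$ surjects onto each factor, so it is all of $(\mathbb Z/3)^k$. This normal subgroup of odd order gives conditions (2) and (3) of Theorem \ref{thm:sim}, and (1) is clear. For instance, take the curves $37a1$, $389a1$, $5077a1$, of ranks $1,2,3$. By Remark \ref{rem:converse}, their twists by $p$ have analytic ranks $1,0,1$ for a positive proportion of primes $p$.
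\end{example}

\section{Proof of Theorem \ref{thm:main}}

Throughout, dimensions are over $\F_2$ and logarithms are to base $2$. We identify $\mu_2$ and $\frac12\mathbb Z/\mathbb Z$ with $\F_2$, so quadratic characters are written additively. We identify $A^\chi(\overline K)$ with $A(\overline K)$, on which $\sigma$ then acts by $(-1)^{\chi(\sigma)}\sigma$. Let $B$ be the dual of $A$, and put
$$n=2g,\qquad W=A[2],\qquad W'=B[2],\qquad G=\Gal(K(W)/K).$$
The modules $W,W'$ and the Weil pairing $e:W\times W'\to\F_2$ are unchanged by twisting. We fix a prime family $\X_\xi$.

\subsection{Selmer groups of prime twists}\label{sec:sel}

We use two standard facts. The first is the Greenberg--Wiles formula \cite[Thm.~8.7.9]{NSW}. For a finite Galois module $M$ with Cartier dual $M^*$ and local conditions $\mathcal L=(\mathcal L_v)$, it reads
\begin{equation}\label{eq:GW}
\frac{|H^1_{\mathcal L}(K,M)|}{|H^1_{\mathcal L^\perp}(K,M^*)|}=\frac{|H^0(K,M)|}{|H^0(K,M^*)|}\prod_v\frac{|\mathcal L_v|}{|H^0(K_v,M)|}.
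\end{equation}
The second concerns the Cassels--Tate pairing $\Sha(A)\times\Sha(B)\to\Q/\mathbb Z$. Its kernels are the maximal divisible subgroups, and dual isogenies are adjoint for it \cite[I.6]{Mil}.

Let $V(A)\subseteq H^1(K,W)$ be the group of classes that are unramified outside $S$ and lie in the Kummer image of $A^{\xi_v}(K_v)$ for each $v\in S$. Write $V=V(A)$ and $V'=V(B)$. By Tate's local duality, their local conditions are exact annihilators of each other.

Let $\chi\in\X_\xi$ and $\p=\p(\chi)$. Let $V_\p\subseteq V$ and $V'_\p\subseteq V'$ consist of the classes that vanish at $\p$, and put $f=\dim H^0(K_\p,W)\le n$. The local conditions for $V$ and $\Sel_2(A^\chi)$ agree away from $\p$, and at $\p$ both have dimension $f$. Hence $V_\p\subseteq\Sel_2(A^\chi)$ and
\begin{equation}\label{eq:codim}
\dim V/V_\p\le f,\qquad \dim\Sel_2(A^\chi)/V_\p\le f.
\end{equation}
The same holds for $B$.

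Let $\langle\ ,\ \rangle_\chi$ be the Cassels--Tate pairing on $\Sel_2(A^\chi)\times\Sel_2(B^\chi)$, and put
$$\kappa_\chi=\{a\in V_\p:\langle a,b\rangle_\chi=0\text{ for all }b\in V'_\p\}.$$
The classes in $\Sel_2(A^\chi)$ that map into the divisible part of $\Sel_{2^\infty}(A^\chi)$ form a space of dimension at least $r_2(A^\chi)$. They pair trivially with everything. Therefore
\begin{equation}\label{eq:rank}
r_2(A^\chi)\le\dim\kappa_\chi+\dim\Sel_2(A^\chi)/V_\p\le\dim\kappa_\chi+f.
\end{equation}

For a finite set of places $\Sigma\supseteq S$, let $K_\Sigma$ be the largest multiquadratic extension of $K$ unramified outside $\Sigma$.

\begin{lemma}\label{lem:cft}
Fix local quadratic characters $\xi'=(\xi'_v)_{v\in\Sigma}$. For $\p\notin\Sigma$, consider the quadratic characters of $G_K$ that restrict to $\xi'$ and whose only ramified prime outside $\Sigma$ is $\p$. Their number depends only on the Frobenius of $\p$ in $\Gal(K_\Sigma/K)$. It is positive if $\xi'$ and this Frobenius are both trivial.
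\end{lemma}

\begin{proof}
By class field theory we are counting the extensions to $\mathbb A_K^\times/K^\times\mathbb A_K^{\times2}$ of a given character of $I=\prod_{v\in\Sigma}K_v^\times\times\prod_{v\notin\Sigma}\mathcal O_v^\times$. An extension exists if and only if this character kills $I\cap K^\times\mathbb A_K^{\times2}$. This says that, for each $y\in K^\times$ of even valuation outside $\Sigma$, we have $\sum_{v\in\Sigma}\xi'_v(y)=0$ exactly when $y$ is a square in $K_\p$. The square roots of these $y$ generate $K_\Sigma$. If extensions exist, their number is the index of $IK^\times\mathbb A_K^{\times2}$ in $\mathbb A_K^\times$, which does not depend on $\p$.
\end{proof}

\subsection{An extremal variety in the isogeny class}

For $v\in S$, fix $\sqrt{d_v}$ with $d_v\in K_v^\times$ corresponding to $\xi_v$. Let $\omega\ne0$ be an invariant $g$-form on $A$. Then $(\sqrt{d_v})^g\omega$ is a $K_v$-rational form on $A^{\xi_v}$. For $v\notin S$, let $\omega_v$ be a N\'eron form of $A$ at $v$. Put
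$$P(A)=\prod_{v\in S}\int_{A^{\xi_v}(K_v)}\bigl|(\sqrt{d_v})^g\omega\bigr|_v\ \cdot\prod_{v\notin S}|\omega/\omega_v|_v.$$
By the product formula, $P(A)$ does not depend on $\omega$.

Let $\psi:A'\to A$ be an isogeny of $2$-power degree. Outside $S$ it pulls N\'eron forms back to N\'eron forms. Computing $P(A')$ with $\psi^*\omega$, we obtain
\begin{equation}\label{eq:vol}
\frac{P(A)}{P(A')}=\prod_{v\in S}\frac{|A^{\xi_v}(K_v)/\psi A'^{\xi_v}(K_v)|}{|A'^{\xi_v}(K_v)[\psi]|}.
\end{equation}
In particular the right side is $1$ when $\psi$ is multiplication by $2$. So \eqref{eq:GW} and \eqref{eq:codim} give
\begin{equation}\label{eq:dual}
\dim V\le\dim V'+n\le\dim V'_\p+2n.
\end{equation}

We call $A$ \emph{extremal} (for $\xi$) if the number
$$\Psi(A)=\dim V(A)+\log P(A)$$
is maximal among the varieties related to $A$ by a $K$-isogeny of $2$-power degree. An isogeny class contains finitely many isomorphism classes \cite{Fal,Zar}, so it has an extremal member.

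\begin{proposition}\label{prop:iso}
Assume that $A$ is extremal. Let $\chi\in\X_\xi$ and $\p=\p(\chi)$. Let $U\subseteq W$ be a $G$-submodule, with annihilator $U^\perp\subseteq W'$. Let $X\subseteq\Sel_2(A^\chi)$ and $Y\subseteq\Sel_2(B^\chi)$ be subspaces lying in the images of $H^1(K,U)$ and $H^1(K,U^\perp)$ respectively. If $\langle X,Y\rangle_\chi=0$, then
$$\dim X+\dim Y\le\dim V'_\p+5n.$$
\end{proposition}

\begin{proof}
Let $A'=A/U$, with dual $B'$. Factor multiplication by $2$ on $A^\chi$ as
$$A^\chi\xrightarrow{\ \phi\ }A'^\chi\xrightarrow{\ \psi\ }A^\chi.$$
The kernel of $\phi$ is $U$, and the kernel of the dual isogeny $\hat\psi:B^\chi\to B'^\chi$ is $U^\perp$. Let $\Sel_\phi$, $\Sel_\psi$, $\Sel_{\hat\psi}$ be the Selmer groups of these isogenies, and let $s_\phi,s_\psi,s_{\hat\psi}$ be their dimensions. The Cassels--Tate pairing of $A^\chi$ induces a pairing $\Sel_\phi\times\Sel_{\hat\psi}\to\F_2$. Let $\rho$ be its rank.

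A class of $H^1(K,U)$ that maps into $X$ dies in every $H^1(K_v,A^\chi)$, so it lies in $\Sel_\phi$. Likewise the preimage of $Y$ lies in $\Sel_{\hat\psi}$. The two preimages are orthogonal, and hence
\begin{equation}\label{eq:a}
\dim X+\dim Y\le s_\phi+s_{\hat\psi}-\rho.
\end{equation}

The sequence $0\to\ker\psi\to A'[2]\xrightarrow{\psi}U\to0$ gives a complex
$$\Sel_\psi\longrightarrow\Sel_2(A'^\chi)\longrightarrow\Sel_\phi,$$
whose first map has kernel of dimension at most $\dim U$. We claim that the image of the second map contains every $a\in\Sel_\phi$ orthogonal to $\Sel_{\hat\psi}$.

Let $\bar a$ be the image of $a$ in $\Sha(A^\chi)$. It is orthogonal to $\Sha(B^\chi)[\hat\psi]$. Isogenies are surjective on the divisible parts of Tate--Shafarevich groups. So $\Sha(B^\chi)[\hat\psi]$ surjects onto the kernel of $\hat\psi$ modulo divisible parts. By duality $\bar a$ lies in the image of $\psi$ modulo divisible parts, and hence $\bar a=\psi(c)$ for some $c\in\Sha(A'^\chi)$. Since $2c=\phi(\bar a)=0$, we can lift $c$ to $\Sel_2(A'^\chi)$. The image of this lift differs from $a$ by the Kummer class of a point of $A'^\chi(K)$, and such a class also lifts to $\Sel_2(A'^\chi)$. This proves the claim. It follows that
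\begin{equation}\label{eq:b}
\dim\Sel_2(A'^\chi)\ge(s_\psi-\dim U)+(s_\phi-\rho).
\end{equation}

Now apply \eqref{eq:GW} to $\Sel_\psi$, whose dual Selmer group is $\Sel_{\hat\psi}$. The local factors at $S$ have product \eqref{eq:vol}. The factor at $\p$ is at least $2^{-n}$, and all other factors are $1$. Thus
\begin{equation}\label{eq:c}
s_\psi-s_{\hat\psi}\ge\log P(A)-\log P(A')-n-\dim U^\perp.
\end{equation}
We have $\dim U+\dim U^\perp=n$, and $\dim\Sel_2(A'^\chi)\le\dim V(A')+n$ by \eqref{eq:codim} for $A'$. So \eqref{eq:a}, \eqref{eq:b} and \eqref{eq:c} give
\begin{align*}
\dim X+\dim Y&\le\dim\Sel_2(A'^\chi)+s_{\hat\psi}-s_\psi+\dim U\\
&\le\Psi(A')-\log P(A)+3n.
\end{align*}
Since $\Psi(A')\le\Psi(A)$, this is at most $\dim V+3n$. We conclude by \eqref{eq:dual}.
\end{proof}

\subsection{Variation of the Cassels--Tate pairing}\label{sec:var}

In this subsection $A$ need not be extremal. Represent the classes of $V$ and $V'$ by cocycles depending linearly on the class. For $a\in V$ and $b\in V'$, the class $a\cup b\in\mathrm{Br}(K)[2]$ is locally trivial everywhere, hence trivial. So we can choose continuous cochains $\gamma_{a,b}:G_K\to\F_2$, bilinear in $(a,b)$, with $d\gamma_{a,b}=a\cup b$. Explicitly,
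\begin{equation}\label{eq:gamma}
\gamma_{a,b}(\sigma\tau)=\gamma_{a,b}(\sigma)+\gamma_{a,b}(\tau)+e(a(\sigma),\sigma b(\tau)).
\end{equation}
Choose a finite Galois extension $L/K$ containing $K(W)$ such that all these cochains factor through its Galois group. Let $\Sigma$ consist of $S$ and the primes ramified in $L$. Replace $L$ by $LK_\Sigma$, which is still unramified outside $\Sigma$, and put
$$\Gamma=\Gal(L/K),\qquad N=\Gal(L/K(W)),\qquad Z=[N,N].$$

Let $\sigma\in\Gamma$ be a Frobenius element at $\p\notin\Sigma$. Then $V_\p$ consists of the $a\in V$ with $a(\sigma)\in(\sigma-1)W$, and similarly for $V'_\p$. For $a\in V_\p$ and $b\in V'_\p$, write $a(\sigma)=(\sigma-1)w$ and put
$$\Phi_\sigma(a,b)=\gamma_{a,b}(\sigma)+e(w,b(\sigma)).$$
This does not depend on $w$, because $W^\sigma$ is orthogonal to $(\sigma-1)W'$.

\begin{lemma}\label{lem:var}
Let $\chi,\chi'\in\X_\xi$ agree at all places of $\Sigma$. Assume that $\p=\p(\chi)$ and $\p'=\p(\chi')$ are distinct and outside $\Sigma$, with Frobenius elements $\sigma,\sigma'\in\Gamma$. Then for $a\in V_\p\cap V_{\p'}$ and $b\in V'_\p\cap V'_{\p'}$ we have
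$$\langle a,b\rangle_\chi+\langle a,b\rangle_{\chi'}=\Phi_\sigma(a,b)+\Phi_{\sigma'}(a,b).$$
\end{lemma}

\begin{proof}
We use the Weil pairing definition \cite[\S12.2]{PS}. Write $d_\chi$ for the coboundary map of $A^\chi$. Choose a cochain $\tilde a$ with values in $A[4]$ and $2\tilde a=a$. Choose a $2$-cochain $\varepsilon$ with values in $\overline K{}^\times$, written additively, such that $d\varepsilon=d_\chi\tilde a\cup b$. For each $v$ choose $Q_v\in A(\overline{K}_v)$ with $d_\chi(2Q_v)=a$ on $G_{K_v}$. Then
$$\langle a,b\rangle_\chi=\sum_v\inv_v\bigl((\tilde a-d_\chi Q_v)\cup b-\varepsilon\bigr).$$
Put $\eta=\chi+\chi'$. Directly from the definition of the coboundary, $d_{\chi'}\tilde a=d_\chi\tilde a+\eta\cup a$. So for $\chi'$ we may use the same $\tilde a$, the cochain $\varepsilon+\eta\cup\gamma_{a,b}$, and some points $Q'_v$. The two terms at $v$ then differ by the invariant of the $\F_2$-valued cocycle
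$$c_v=(d_\chi Q_v-d_{\chi'}Q'_v)\cup b+\eta\cup\gamma_{a,b}.$$
There are three cases.
\begin{enumerate}
\item Let $v\in\Sigma$. Then $\eta_v=0$. We take $Q'_v=Q_v$ and get $c_v=0$.
\item Let $v\notin\Sigma\cup\{\p,\p'\}$. The points $4Q_v$ and $4Q'_v$ are $K_v$-rational on the respective twists. These twists have good reduction at $v\nmid2$, so $Q_v$ and $Q'_v$ are defined over $K_v^{\mathrm{ur}}$. Thus $c_v$ is inflated from $\Gal(K_v^{\mathrm{ur}}/K_v)\cong\widehat{\mathbb Z}$, and its class is zero.
\item Let $v=\p$; the case of $\p'$ is symmetric. On $G_{K_\p}$ we have $a=dw$ with $w\in W$. Take $Q_v=Q'_v$ with $2Q_v=w$. Then $c_v=\eta\cup(w\cup b+\gamma_{a,b})$. The second factor is an unramified character whose value at Frobenius is $\Phi_\sigma(a,b)$. As $\eta$ is ramified at $\p$, we get $\inv_\p c_\p=\Phi_\sigma(a,b)$.
\end{enumerate}
Summing over $v$ proves the lemma.
\end{proof}

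On $N$, the cocycles $a$ and $b$ are $\Gamma$-equivariant homomorphisms, so they vanish on $Z$. By \eqref{eq:gamma}, sending $z\in Z$ to the bilinear form $\beta_z(a,b)=\gamma_{a,b}(z)$ is a homomorphism. Also by \eqref{eq:gamma},
\begin{equation}\label{eq:comm}
\beta_{[s,t]}(a,b)=e(a(s),b(t))+e(a(t),b(s))\qquad(s,t\in N).
\end{equation}
Replacing $\sigma$ by $z\sigma$ with $z\in Z$ changes neither its action on $W$ nor the values $a(\sigma),b(\sigma)$. It replaces $\Phi_\sigma$ by $\Phi_\sigma+\beta_z$.

Pick $\chi\in\X_\xi$ uniformly at random with $\mathrm N\p(\chi)\le x$ and $\p(\chi)\notin\Sigma$. Then pick $\sigma$ uniformly in the Frobenius class of $\p(\chi)$. We call $(\xi',\sigma)$ the \emph{type}, where $\xi'=(\chi_v)_{v\in\Sigma}$. By Lemma \ref{lem:cft} and Chebotarev's theorem, the type has a limiting distribution as $x\to\infty$, and
\begin{equation}\label{eq:inv}
\text{this distribution is invariant under }(\xi',\sigma)\mapsto(\xi',\tau\sigma)\text{ for all }\tau\in[\Gamma,\Gamma].
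\end{equation}
Every type that occurs has positive probability. From now on, probabilities refer to this limit. A \emph{block} is a set of types $\{\xi'\}\times Z\sigma$ of positive probability.

\begin{proposition}\label{prop:equi}
On each block, the image of $\sigma$ in $G$ and the spaces $V_\p,V'_\p$ are constant. The restriction of $\langle\ ,\ \rangle_\chi$ to $V_\p\times V'_\p$ depends only on the type. If $C$ is one of its values on a block, then on that block it is distributed as $C+\beta_z$, with $z$ uniform in $Z$.
\end{proposition}

\begin{proof}
The first assertion was noted above. Each type that occurs does so for infinitely many primes, so Lemma \ref{lem:var} gives the second. The same lemma shows that the pairings of types $(\xi',\sigma)$ and $(\xi',z\sigma)$ differ by $\beta_z$. These types are equally likely by \eqref{eq:inv}.
\end{proof}

Fix a block and a value $C$. For a $G$-submodule $U\subseteq W$ put
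$$Y_U=\{b\in V'_\p:b(N)\subseteq U^\perp\},\qquad X_U=\{a\in V_\p:a(N)\subseteq U,\ C(a,Y_U)=0\}.$$
Let $\nu(U)$ be the number of $G$-invariant symmetric bilinear forms on $U$.

\begin{lemma}\label{lem:moment}
The mean of $|\kappa_\chi|$ on the block is at most
$$\sum_U\nu(U)\frac{|X_U|\,|Y_U|}{|V'_\p|},$$
where $U$ runs over the $G$-submodules of $W$.
\end{lemma}

\begin{proof}
Let $a\in V_\p$. Then $U=a(N)$ is a $G$-submodule. Put
$$Y(a)=\{b\in V'_\p:\beta_z(a,b)=0\text{ for all }z\in Z\}.$$
As $z$ varies, $\beta_z(a,\cdot)$ is uniformly distributed among the linear forms on $V'_\p$ that kill $Y(a)$. So the probability that $a\in\kappa_\chi$ is $|Y(a)|/|V'_\p|$ if $C(a,Y(a))=0$, and is zero otherwise. By \eqref{eq:comm} we have $Y_U\subseteq Y(a)$. Hence the probability is zero unless $a\in X_U$.

Let $b\in Y(a)$. By \eqref{eq:comm}, the form $(s,t)\mapsto e(a(s),b(t))$ on $N$ is symmetric. It depends on $s$ only through $a(s)$, so it depends on $t$ only through $a(t)$. It therefore defines a $G$-invariant symmetric form on $U$. This form is linear in $b$, and it vanishes exactly when $b\in Y_U$. Thus $|Y(a)|\le\nu(U)|Y_U|$. Summing over $a$ gives the lemma.
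\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Isogenous varieties have the same places of bad reduction and the same values $r_2(A^\chi)$. So we may assume that $A$ is extremal. Fix a block, a character $\chi_0$ belonging to it, and let $C$ be the pairing of $\chi_0$.

Let $U\subseteq W$ be a $G$-submodule. The image of $X_U$ in $H^1(K,W/U)$ vanishes over $K(W)$, so it lies in $H^1(G,W/U)$. Similarly $Y_U$ maps into $H^1(G,W'/U^\perp)$. Let $X\subseteq X_U$ and $Y\subseteq Y_U$ be the kernels of these two maps. They come from $H^1(K,U)$ and $H^1(K,U^\perp)$, and they are orthogonal for $C$. Proposition \ref{prop:iso}, applied to $\chi_0$, gives
$$|X|\,|Y|\le2^{5n}|V'_\p|.$$
The group $G\subseteq\mathrm{GL}_n(\F_2)$ can be generated by at most $\log|G|\le n^2$ elements, and a cocycle is determined by its values on generators. The dimensions of $W/U$ and $W'/U^\perp$ add up to $n$. Hence
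$$[X_U:X]\,[Y_U:Y]\le|H^1(G,W/U)|\,|H^1(G,W'/U^\perp)|\le2^{n^3}.$$
There are at most $2^{n^2}$ subspaces $U$, and $\nu(U)\le2^{n^2}$. By Lemma \ref{lem:moment}, the mean of $|\kappa_\chi|$ on the block is at most $2^{n^3+2n^2+5n}$.

By \eqref{eq:rank} we have $2^{r_2(A^\chi)}\le2^n|\kappa_\chi|$. Moreover
$$n^3+2n^2+6n=8g^3+8g^2+12g\le28g^3.$$
Averaging over the finitely many blocks proves the first assertion. The other two follow from Jensen's and Markov's inequalities.\qed

\section{Proofs of Theorems \ref{thm:sp}, \ref{thm:sim} and \ref{thm:ell}}

In this section $A$ is principally polarized, and we do not change it by an isogeny. We identify $W'=W$ and $V'=V$, and use the same cocycles on both sides.

\subsection{Proof of Theorem \ref{thm:sp}}

Put $h=|H^1(G,W)|$. Then $h\le2$, by \cite{Pol} for $g\ge2$ and directly for $g=1$. The only submodules of $W$ are $0$ and $W$, and we have $\nu(0)=1$ and $\nu(W)=2$. The spaces $X_0$ and $Y_W$ consist of classes vanishing on $N$, so each has at most $h$ elements. By Lemma \ref{lem:moment}, the mean of $|\kappa_\chi|$ on every block is at most $3h\le6$.

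By \eqref{eq:rank} we have $2^{r_2(A^\chi)}\le|W^\sigma|\,|\kappa_\chi|$, and $|W^\sigma|$ is constant on blocks. The group $[G,G]$ is transitive on $W\setminus\{0\}$: it is $A_3$ for $g=1$, $A_6$ for $g=2$, and $G$ otherwise. So the mean of $|W^\sigma|$ over any coset of $[G,G]$ is $2$. By \eqref{eq:inv} its overall mean is also $2$, and we obtain the bound $12$.\qed

\subsection{Large mod 2 image}

\begin{lemma}\label{lem:large}
Let $A=\prod A_i$ satisfy (1) and (2) of Theorem \ref{thm:sim}, and let $\X_\xi$ be any prime family. Choose a basis of each $V_i=V(A_i)$, and let $m_i=\dim V_i$.
\begin{enumerate}
\item Evaluation of the basis cocycles maps $N$ onto $\bigoplus_iA_i[2]^{m_i}$.
\item The Cassels--Tate pairing on each $\Sel_2(A_i^\chi)$ is alternating.
\item The map $z\mapsto(\beta_z|_{V_i\times V_i})_i$ sends $Z$ onto the group of all tuples of alternating forms.
\end{enumerate}
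\end{lemma}

\begin{proof}
(1) The image is a submodule of a semisimple $G$-module. If it were proper, a nonzero homomorphism to some $A_i[2]$ would kill it. By Schur's lemma, some nonzero class of $V_i$ would then vanish on $N$. This contradicts $H^1(G,A_i[2])=0$.

(2) The obstruction of Poonen--Stoll \cite{PS} to the pairing being alternating comes from a class in $H^1(G,A_i[2])$; see \cite[\S2.2]{Mor}. This group is zero.

(3) By \eqref{eq:comm} every $\beta_z$ is alternating. Let $a\ne b$ be basis elements of $V_i$, and choose $w,w'\in A_i[2]$ with $e(w,w')=1$. By (1) there is $s\in N$ with $a(s)=w$ on which all other basis cocycles vanish. Likewise there is $t\in N$ with $b(t)=w'$ on which all the others vanish. Then $\beta_{[s,t]}$ is $1$ at $(a,b)$ and $(b,a)$, and $0$ at all other pairs of basis elements. These forms span the group in question.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sim}}

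The set $\X_\xi$ is nonempty by Lemma \ref{lem:cft}, and $V_i=\Sel_2(A_i)$ because $\xi$ is trivial. Choose $\tau\in\Gamma$ with $W^\tau=0$, and put $\sigma=\tau^2$. Then $\sigma-1=(\tau-1)^2$ is invertible on $W$, and $\sigma$ is trivial on $K_\Sigma$. By Lemma \ref{lem:cft}, the type $(\xi',\sigma)$ with $\xi'$ trivial occurs.

On its block we have $f=0$, so $\Sel_2(A_i^\chi)=V_i$ by \eqref{eq:codim}. By Proposition \ref{prop:equi} and Lemma \ref{lem:large}, every tuple of alternating forms on the $V_i$ occurs, with positive probability, as the tuple of Cassels--Tate pairings. Take each form of the largest possible rank. Its kernel has dimension $0$ or $1$ according to the parity of $m_i$, and this dimension bounds $r_2(A_i^\chi)$ by \eqref{eq:rank}.\qed

\subsection{Proof of Theorem \ref{thm:ell}}

The curve $E$ satisfies the hypotheses of Lemma \ref{lem:large}. Fix a prime family of signed primes $d=\pm p$. The root number of $E^{(d)}$ is constant on it. Indeed, the local root numbers at $S$ depend only on $\xi$, and the one at $p$ is $(\frac{-1}{p})$, which is determined by $\xi_2$ and $\xi_\infty$.

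Put $m=\dim V$ and $j=\dim V/V_p$. Let $V^p\supseteq V$ be the group obtained by dropping the condition at $p$. By \eqref{eq:GW}, $\dim V^p/V_p=f$. The Kummer image of $E^{(d)}$ at $p$ meets the unramified subgroup trivially \cite[Lem.~2.11]{MR}. So the subgroups $V$ and $\Sel_2(E^{(d)})$ of $V^p$ intersect in $V_p$, and \eqref{eq:rank} gives
\begin{equation}\label{eq:ell}
r_2(E^{(d)})\le\dim\kappa_\chi+f-j.
\end{equation}
On each block, $\kappa_\chi$ is the kernel of a uniformly random alternating form on the space $V_p$ of dimension $m-j$. In particular, the right side of \eqref{eq:ell} has the parity of $m+f$.

Let $\alpha_m$ be the probability that an alternating form on $\F_2^m$ has kernel of dimension at most one. The classical count of alternating matrices gives
$$\alpha_{2l}=\prod_{i=1}^{l}(1-2^{1-2i})\ge\delta,\qquad\alpha_{2l+1}=2\alpha_{2l+2}\ge2\delta.$$

By \eqref{eq:inv}, the image of $\sigma$ in $S_3$ is uniform on each coset of $A_3$ that occurs. Since $W$ has no nonzero coinvariants, Lemma \ref{lem:large}(1) shows that $[\Gamma,N]$ maps onto $W^m$. So by \eqref{eq:inv} again, given the image of $\sigma$ in $S_3$, the localization map $V\to W/(\sigma-1)W\cong\F_2^f$ is a uniformly random linear map. Its rank is $j$.

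For each coset, we now compute the probability $\pi$ that the right side of \eqref{eq:ell} is at most $1$. Terms with a negative index have coefficient zero.

\emph{The coset of transpositions.} Here $f=1$, and $j=1$ with probability $1-2^{-m}$. Thus
$$\pi=\begin{cases}(1-2^{-m})\alpha_{m-1}=\alpha_{m+1},&m\text{ odd},\\
(1-2^{-m})\alpha_{m-1}+2^{-m}\alpha_m=\alpha_{m+1},&m\text{ even}.\end{cases}$$

\emph{The coset $A_3$.} We have $f=0$ with probability $2/3$ and $f=2$ with probability $1/3$. When $f=2$, the values $j=2$ and $j=1$ have probabilities
$$u_2=(1-2^{-m})(1-2^{1-m}),\qquad u_1=3\cdot2^{-m}(1-2^{-m}).$$
Thus
$$\pi=\begin{cases}\frac23\alpha_m+\frac13u_2\alpha_{m-2}=(1-\frac13\,2^{-m})\alpha_m\ge\alpha_{m+2},&m\text{ even},\\[3pt]
\frac23\alpha_m+\frac13(u_2\alpha_{m-2}+u_1\alpha_{m-1})=(1-\frac13\,2^{-m-1})\alpha_m\ge\alpha_{m+2},&m\text{ odd}.\end{cases}$$

In all cases $\pi\ge\delta$ if $m+f$ is even, and $\pi\ge2\delta$ if $m+f$ is odd. By \cite{Mon}, the root number of $E^{(d)}$ is $(-1)^{r_2(E^{(d)})}$. If a coset with $m+f$ even occurs, then some twist in the family has $r_2=0$, so the root number is $+1$. Hence a family of root number $+1$ has $r_2=0$ with lower density at least $\delta$. A family of root number $-1$ has $r_2=1$ with lower density at least $2\delta$.

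Finally let $p^*=(-1)^{(p-1)/2}p$, and let $N_E$ be the conductor of $E$. The root numbers of $E^{(p^*)}$ and $E$ differ by the factor $(\frac{-N_E}{p})$, so each sign occurs for half of the $p^*$. Applying this to $E^{(-1)}$ gives the same for the $-p^*$. Therefore $r_2(E^{(d)})\le1$ on a set of signed primes of lower density at least $3\delta/2>0.629$.\qed

\end{document}
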